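\documentclass[11pt,reqno]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\paren}[1]{\left(#1\right)}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dist}{dist}

\title{Infinite sequences without small triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given an infinite sequence in the unit square, must its first $n$ points span a triangle of area at most $n^{-2+o(1)}$ for infinitely many $n$? Schmidt showed in 1972 that the smallest area can be kept above a constant multiple of $n^{-2}$. We show that the answer is no: there is a sequence whose first $n$ points, for every $n$, span only triangles of area $\Omega(n^{-2+1/25000})$.

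This is a power improvement for the on-line Heilbronn triangle problem. For point sets that are allowed to depend on $n$, such an improvement was recently obtained by OpenAI. Our argument is elementary and does not assume that result.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The on-line triangle problem}

Heilbronn's triangle problem asks how to place $n$ points in the unit square so that no three of them span a triangle of small area. Write $\Delta(p_1,\dots,p_n)$ for the least area of a triangle $p_ap_bp_c$ with $a<b<c\le n$, and $H(n)$ for its maximum over all $p_1,\dots,p_n\in[0,1]^2$. (Throughout, $A\lesssim B$ stands for $A\le CB$ with an absolute constant $C$, and $A\asymp B$ stands for $A\lesssim B\lesssim A$.)

Heilbronn conjectured that $H(n)\lesssim n^{-2}$, and Erd\H{o}s attained this order with a parabola modulo a prime (see \cite{Rot51}). Koml\'os, Pintz, and Szemer\'edi \cite{KPS82} disproved the conjecture by gaining a factor of $\log n$. The exponent stood until a recent preprint of OpenAI \cite{OAI26}, which proves that $H(n)\gtrsim n^{-2+\eta}$ for some $\eta>0$. Niedbala Giraudin then obtained the explicit value $\eta=1/177022$, as reported in \cite{BG26}. In the other direction, Cohen, Pohoata, and Zakharov \cite{CPZ25} proved that $H(n)\le n^{-7/6+o(1)}$.

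In these constructions the number of points is fixed at the outset. In the \emph{on-line} problem \cite{Bar04,BS07}, points are placed one after another, are never moved, and may be inspected at any time. Thus a single sequence has to work for all $n$. An incremental construction of Schmidt \cite{Sch72} gives a sequence with $\Delta(p_1,\dots,p_n)\gtrsim n^{-2}$, and we know of no earlier improvement of this exponent.

\begin{question}\label{qn:main}
Is Schmidt's exponent optimal for sequences? That is, for every $\epsilon>0$, does every sequence in $[0,1]^2$ satisfy $\Delta(p_1,\dots,p_n)\le n^{-2+\epsilon}$ for infinitely many $n$?
\end{question}

Good finite configurations do not by themselves answer this question. If two configurations of $n$ points are placed independently, one expects about $n^3\delta$ triangles of area at most $\delta$ with vertices in both. Once $\delta$ is much larger than $n^{-2}$, these are too many to remove by deleting points. A similar obstacle is familiar for Sidon sets, where beating the greedy exponent with an infinite sequence required a new construction of Ruzsa \cite{Ruz98}, long after optimal finite sets were known.

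Our main result answers Question~\ref{qn:main} in the negative.

\begin{theorem}\label{thm:main}
There are a constant $c_0>0$ and an infinite sequence $p_1,p_2,\dots$ in $[0,1]^2$ such that
\[
\Delta(p_1,\dots,p_n)\ge c_0\,n^{-2+1/25000}\qquad\text{for every } n\ge3.
\]
\end{theorem}

In particular, the theorem contains the power improvement for $H(n)$, with a larger exponent than the one quoted above. We have not optimized the exponent, and the proof is probabilistic, so it does not give an explicit sequence.

Bhowmick and Gottwald \cite{BG26} recently constructed a sequence in which every strip containing three of the first $n$ points has width $\gtrsim n^{-194/103}$. A bound on widths does not give the same bound on areas, since a triangle may have three short sides.

The true exponent remains unknown, for sequences as well as for finite sets. We also do not know whether the two exponents differ.

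\begin{question}
Is there a sequence in $[0,1]^2$ with $\Delta(p_1,\dots,p_n)\ge n^{-o(1)}H(n)$?
\end{question}

\subsection{The method}

We take from \cite{OAI26} the following plan. Give the points labels in a finite field, use a norm of odd degree to ensure that three distinct labels never produce a small triangle, and delete the few small triangles that have a repeated label.

We carry out this plan with alternating bilinear forms. A random symmetric matrix ties the area of a triangle, modulo a small number, to the values of such a form on its labels. (Averaging over symmetric matrices modulo the integers was used by Buser and Sarnak \cite{BuS94} in their study of symplectic lattices.) The point for the on-line problem is that one matrix serves all scales simultaneously. Each point can then carry labels for two consecutive scales, so that any three points with comparable indices have a scale in common.

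Section~\ref{sec:prelim} collects some elementary facts, Section~\ref{sec:labels} constructs the labels, and Section~\ref{sec:construction} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Areas and symmetric matrices}

For two triples of vectors $f=(f_1,f_2,f_3)$ and $g=(g_1,g_2,g_3)$ in $\RR^r$, define
\begin{align}
[f,g]&=(f_2-f_3)\cdot g_1+(f_3-f_1)\cdot g_2+(f_1-f_2)\cdot g_3\label{eq:bracket}\\
&=(f_2\cdot g_1-f_1\cdot g_2)+(f_3\cdot g_2-f_2\cdot g_3)+(f_1\cdot g_3-f_3\cdot g_1).\label{eq:pairs}
\end{align}
When $r=1$, the number $\abs{[x,y]}$ is twice the area of the triangle with vertices $(x_k,y_k)$. In general, $[f,g]$ is the sum of the brackets of the individual coordinates. If the $l$-th coordinates satisfy $0\le f_{k,l}\le U_l$ and $\abs{g_{k,l}}\le V_l$ for $k=1,2,3$, then
\begin{equation}\label{eq:size}
\abs{[f,g]}\le3\sum_{l=1}^rU_lV_l.
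\end{equation}
The bracket is unchanged when a common vector is added to all $f_k$, or to all $g_k$. Together with \eqref{eq:pairs}, this shows that for every symmetric matrix $S$ and every vector $s$,
\begin{equation}\label{eq:zero}
[v,\theta]=0\qquad\text{whenever }\theta_k=Sv_k+s\text{ for }k=1,2,3.
\end{equation}
For three points that are not collinear, there is no other relation.

\begin{lemma}\label{lem:symmetric}
Let $r\ge2$. Let $S$ range over real symmetric $r\times r$ matrices, and let $s$ range over $\RR^r$.
\begin{enumerate}
\item[(a)] If $v_1,v_2,v_3\in\RR^r$ are not collinear, then $(Sv_k+s)_{k=1}^3$ ranges over the whole hyperplane $\{\theta:[v,\theta]=0\}$.
\item[(b)] If $v_1\ne v_2$, then $(Sv_1+s,Sv_2+s)$ ranges over $\RR^r\times\RR^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $[v,\theta]=0$. After translating, we may assume that $v_3=\theta_3=0$, so that $v_2\cdot\theta_1=v_1\cdot\theta_2$. Extend $v_1,v_2$ to a basis $b_1=v_1,b_2=v_2,b_3,\dots,b_r$. Prescribe the first two rows of a symmetric bilinear form in this basis to be $(\theta_1\cdot b_l)_l$ and $(\theta_2\cdot b_l)_l$. This is possible because the $(1,2)$ and $(2,1)$ entries agree. The standard matrix $S$ of this form satisfies $Sv_1=\theta_1$ and $Sv_2=\theta_2$.

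(b) Choose $v_3$ off the line through $v_1$ and $v_2$. Given $\theta_1$ and $\theta_2$, we can solve $[v,\theta]=0$ for $\theta_3$ because $v_1-v_2\ne0$. Now apply (a).
\end{proof}

\subsection{Lattice points in general position}

As in Behrend's construction \cite{Beh46}, strict convexity supplies many lattice points with no three on a line. List $\ZZ_{\ge0}^4$ as $t_1,t_2,\dots$ in nondecreasing order of the largest coordinate. All coordinates of $t_n$ are then at most $n^{1/4}$. Set
\begin{equation}\label{eq:z}
z_n=(t_n,\,t_n\cdot t_n)\in\ZZ^5\cap\paren{[0,n^{1/4}]^4\times[0,4n^{1/2}]}.
\end{equation}
The points $z_n$ are distinct and lie on the graph of a strictly convex function, so no three of them are collinear.

\subsection{A divisor sum}

Let $\tau$ be the divisor function. For integers $A\ne0$ and $T\ge1$,
\begin{equation}\label{eq:gcd}
\sum_{0<\abs{B}\le T}\frac{\gcd(A,B)}{\abs B}
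\le\sum_{d\mid A}\ \sum_{\substack{0<\abs B\le T\\ d\mid B}}\frac d{\abs B}
\le2\tau(\abs A)(1+\log T),
\end{equation}
where $d$ runs over the positive divisors of $A$. We will combine this with the standard bound $\tau(k)=k^{o(1)}$.

\section{Labels}\label{sec:labels}

In this section we find $q^5$ pairs of integer vectors such that the bracket of any three is a nonzero integer of size $O(q^4)$. The gap between $q^5$ and $q^4$ is the source of the improvement in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:labels}
For every prime $q\ge5$ there are maps $\xi,\zeta\colon\FF_{q^5}\to\ZZ^{528}$, with all coordinates of $\xi$ in $[0,q]$ and all coordinates of $\zeta$ in $[0,48q^3]$, such that
\[
\big[(\xi(\lambda_k))_{k=1}^3,\,(\zeta(\lambda_k))_{k=1}^3\big]\ne0
\]
whenever $\lambda_1,\lambda_2,\lambda_3\in\FF_{q^5}$ are distinct.
\end{proposition}

\begin{proof}
Let $\Nm\colon\FF_{q^5}\to\FF_q$ be the norm. It vanishes only at $0$, and $\Nm(-\lambda)=-\Nm(\lambda)$ since the degree is odd. For $e\in\{1,3\}$, consider the alternating matrix over $\FF_q$, indexed by $\lambda,\mu\in\FF_{q^5}$, with entries
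\[
\Nm(\lambda-\mu)^e=\prod_{i=0}^4\big(\lambda^{q^i}-\mu^{q^i}\big)^e.
\]
The product expands into $(e+1)^5$ terms, each a function of $\lambda$ times a function of $\mu$. Rank does not change under field extension, so the matrix has rank at most $(e+1)^5$ over $\FF_q$. This is $32$ for $e=1$ and $1024$ for $e=3$.

By the normal form for alternating bilinear forms, we can therefore write
\[
\Nm(\lambda-\mu)^e=\xi^{(e)}(\mu)\cdot\zeta^{(e)}(\lambda)-\xi^{(e)}(\lambda)\cdot\zeta^{(e)}(\mu),
\]
where $\xi^{(1)},\zeta^{(1)}$ take values in $\FF_q^{16}$ and $\xi^{(3)},\zeta^{(3)}$ take values in $\FF_q^{512}$. Lift all coordinates to $\{0,\dots,q-1\}$, and put
\[
\xi=(\xi^{(1)},\xi^{(3)}),\qquad\zeta=(\zeta^{(1)},48q^2\zeta^{(3)}).
\]

Fix $\lambda_1,\lambda_2,\lambda_3$, and let $F_e\in\ZZ$ be the bracket of $\xi^{(e)}$ and $\zeta^{(e)}$ on this triple. The bracket in the statement equals $F_1+48q^2F_3$, and $\abs{F_1}<48q^2$ by \eqref{eq:size}. If it vanishes, then $F_1=F_3=0$. Write
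\[
\alpha_1=\Nm(\lambda_1-\lambda_2),\qquad\alpha_2=\Nm(\lambda_2-\lambda_3),\qquad\alpha_3=\Nm(\lambda_3-\lambda_1).
\]
Reducing modulo $q$ and using \eqref{eq:pairs}, we get
\[
\alpha_1+\alpha_2+\alpha_3=0\qquad\text{and}\qquad\alpha_1^3+\alpha_2^3+\alpha_3^3=0.
\]
The first equation implies $\alpha_1^3+\alpha_2^3+\alpha_3^3=3\alpha_1\alpha_2\alpha_3$. Since $q\ne3$, some $\alpha_k$ is zero, and so two of the labels coincide.
\end{proof}

\section{Construction}\label{sec:construction}

We begin with an informal description in Section~\ref{subsec:idea}. The proof does not depend on it and starts in Section~\ref{subsec:setup}.

\subsection{A single scale}\label{subsec:idea}

Suppose first that we want $N$ points, with $N$ known in advance. Take an integer $T$ close to $N^2$, a prime $q$ that is a small power of $T$, and an integer $R$ that is a large multiple of $q^4$. Give the $n$-th point a random label $\lambda_n$, and set
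\[
u_n=(z_n,\xi(\lambda_n)),\qquad\phi_n=\big(0,\zeta(\lambda_n)/(RT)\big).
\]
For random $S$ and $s$, write $S(x,u_n)+s=(\theta^0,\theta')$, where $\theta^0$ is the first coordinate. Among the $T$ multiples of $1/T$ in $[0,1)$, we look for a value $x=x_n$ that makes $\theta'$ very close to $\phi_n$ modulo $1/T$. We then take $y_n$ to be the fractional part of $\theta^0$.

By \eqref{eq:zero}, any three points have $[x,y]\approx-[u,\phi]$ modulo $1/T$. Thus three distinct labels force an area $\gtrsim1/(RT)$. A label is repeated with probability $O(q^{-5})$, and in that case the triangle is small with probability roughly $1/T$. Deletion therefore allows $N^2\approx q^5T$, and the least area is about $q/N^2$.

For a sequence, we keep $S$ and $s$ fixed and let $T$ grow with the index, multiplying it by $R$ at each stage. The labels of consecutive stages then affect consecutive digits of the area.

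\subsection{The random sequence}\label{subsec:setup}

Set
\[
\eta=\frac1{25000},\qquad\kappa=\frac1{40000},\qquad\gamma=10^{-7},\qquad\rho=1+4\kappa,\qquad m=5+2\cdot528=1061.
\]
Let $T_1\ge5^{1/\kappa}$ be an integer constant, to be fixed below. For $j\ge1$, let $q_j$ be the least prime that is at least $T_j^\kappa$, and define
\[
R_j=10^6q_j^4,\qquad T_{j+1}=R_jT_j,\qquad\epsilon_j=\frac1{10^5T_{j+2}},\qquad N_j=\epsilon_j^{-1/(2-\eta)}.
\]
By Bertrand's postulate,
\begin{equation}\label{eq:growth}
q_j\asymp T_j^\kappa,\qquad T_{j+1}\asymp T_j^\rho,\qquad N_j\asymp T_j^{\rho^2/(2-\eta)},
\end{equation}
with constants independent of $T_1$. \emph{Stage $j$} is the set of indices $I_j=\ZZ\cap[N_j,N_{j+1})$. Put $\delta_n=n^{-2+\eta}$. Then
\begin{equation}\label{eq:stage}
\delta_n\le\epsilon_j\quad\text{and}\quad n\lesssim T_j^{0.51}\qquad\text{for all }n\in I_j.
\end{equation}

Fix a large integer $J$. Until the last step of the proof we consider only indices in $I_1\cup\dots\cup I_J$. No implied constant will depend on $J$.

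\medskip\noindent\emph{Labels.}
Let $\xi_j,\zeta_j$ be the maps of Proposition~\ref{prop:labels} for the prime $q_j$. Each $n\in I_j$ receives two labels
\[
\lambda_n^j\in\FF_{q_j^5}\qquad\text{and}\qquad\lambda_n^{j+1}\in\FF_{q_{j+1}^5},
\]
which we call its labels of \emph{level} $j$ and $j+1$. All labels are uniform and independent.

Split the coordinates of $\RR^m$ into an initial block of length $5$, an \emph{even} block of length $528$, and an \emph{odd} block of length $528$. For $n\in I_j$, define $u_n\in\ZZ^m$ and $\phi_n\in\RR^m$ as follows.
\begin{itemize}
\item In the initial block, $u_n$ equals the vector $z_n$ of \eqref{eq:z}, and $\phi_n$ equals $0$.
\item For $k\in\{j,j+1\}$, in the block with the parity of $k$, the vector $u_n$ equals $\xi_k(\lambda_n^k)$ and $\phi_n$ equals $\zeta_k(\lambda_n^k)/T_{k+1}$.
\end{itemize}
Whatever the labels are, the vectors $u_n$ are distinct and no three of them are collinear.

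\medskip\noindent\emph{Tolerances.}
Let
\[
U_{j,l}=\begin{cases}N_{j+2}^{1/4}&\text{if }1\le l\le4,\\ 4N_{j+2}^{1/2}&\text{if }l=5,\\ q_{j+2}&\text{if }6\le l\le m.\end{cases}
\]
These numbers are at least $1$ and nondecreasing in $j$. For every index $n$ of stage at most $j+1$, the $l$-th coordinate of $u_n$ lies in $[0,U_{j,l}]$. By \eqref{eq:growth},
\[
\prod_{l=1}^m\frac{T_j\epsilon_j}{U_{j,l}}\asymp T_j^{-\beta},
\]
where
\[
\beta=1061(\rho^2-1)+\frac{3\rho^4}{2(2-\eta)}+1056\kappa\rho^2<0.2123+0.7504+0.0265<0.99.
\]
We fix $T_1$ so large that this product is at least $T_j^{\gamma-1}$ for every $j$. We can then choose a box $E_j=\prod_{l=1}^m[0,\ell_{j,l}]$ with
\begin{equation}\label{eq:box}
\ell_{j,l}\le\frac{\epsilon_j}{U_{j,l}}\qquad\text{and}\qquad\prod_{l=1}^m(T_j\ell_{j,l})=T_j^{\gamma-1}.
\end{equation}
Its sides are shorter than $1/T_j$, so it occupies exactly a $T_j^{\gamma-1}$ fraction of the torus $\RR^m/T_j^{-1}\ZZ^m$.

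\medskip\noindent\emph{Points.}
Choose a symmetric $(m+1)\times(m+1)$ matrix $S$ and a vector $s\in\RR^{m+1}$, with entries uniform in $[0,T_J)$ and independent apart from the symmetry. For each index $n$, choose $w_n$ uniformly in $[0,1]$. These choices are independent of one another and of the labels.

Let $X_j=T_j^{-1}\ZZ\cap[0,1)$, so that $X_1\subseteq X_2\subseteq\cdots$. For $n\in I_j$ and $x\in X_j$, write
\[
\theta_{n,x}=S(x,u_n)+s=(\theta^0_{n,x},\theta'_{n,x})\in\RR\times\RR^m.
\]
We say that $x$ is \emph{admissible} for $n$ if
\[
\theta'_{n,x}\in\phi_n+E_j+T_j^{-1}\ZZ^m.
\]
We say that $n$ is \emph{placed} if some $x\in X_j$ is admissible for it. In that case, let $x_n$ be the least admissible value, and set
\[
y_n=\{\theta^0_{n,x_n}\}+\epsilon_jw_n,
\]
where braces denote the fractional part. Thus $(x_n,y_n)\in[0,1]\times[0,2]$.

The following observation underlies all of our probability estimates. Condition on the labels, and let $\Gamma_j=\ZZ\times T_j^{-1}\ZZ^m$. For $n\in I_j$ and $x\in X_j$, the vector $T_J(x,u_n)$ is integral. Hence the class of $\theta_{n,x}$ modulo $\Gamma_j$ depends only on the entries of $(S,s)$ modulo $T_J$, and it is a continuous homomorphism on the torus of such pairs. A continuous homomorphism of compact groups sends Haar measure to the Haar measure of its image. So any finite collection of these classes is uniformly distributed on the subgroup of its possible values.

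\begin{lemma}\label{lem:placed}
Let $n\in I_j$. The probability that $n$ is not placed is at most $T_j^{-\gamma}$. The probability that $n$ is placed and $x_n=x_a$ for some placed $a<n$ is $O(T_j^{-\gamma})$.
\end{lemma}

\begin{proof}
Condition on the labels. By the observation above and Lemma~\ref{lem:symmetric}(b), the classes of $\theta_{n,x}$ for distinct pairs $(n,x)$ are uniform and pairwise independent. By \eqref{eq:box}, the number of admissible values for $n$ has mean $T_j^\gamma$ and variance at most $T_j^\gamma$. Chebyshev's inequality gives the first claim.

For $a<n$ with $a\in I_i$, the probability that some $x\in X_i$ is admissible for both $a$ and $n$ is at most $T_i\cdot T_i^{\gamma-1}T_j^{\gamma-1}\le T_j^{2\gamma-1}$. By \eqref{eq:stage} there are $O(T_j^{0.51})$ choices of $a$, which gives the second claim.
\end{proof}

Call a triple of indices $a<b<c$ \emph{bad} if all three are placed, the numbers $x_a,x_b,x_c$ are distinct, and
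\[
\abs{[x,y]}\le\delta_c.
\]
Here and below, brackets are taken over the triple $(a,b,c)$.

\subsection{Bad triples have repeated labels}

The next lemma is deterministic.

\begin{lemma}\label{lem:repeat}
Let $a<b<c$ be a bad triple with $a\in I_i$ and $c\in I_j$, where $i\in\{j-1,j\}$. Then two of $\lambda_a^j,\lambda_b^j,\lambda_c^j$ coincide. If $i=j$, then two of $\lambda_a^{j+1},\lambda_b^{j+1},\lambda_c^{j+1}$ coincide as well.
\end{lemma}

\begin{proof}
For $n\in\{a,b,c\}$, abbreviate $\theta_n=\theta_{n,x_n}$. By admissibility and \eqref{eq:box}, we can write
\[
\theta'_n=\phi_n+e_n+g_n\qquad\text{and}\qquad y_n=\theta^0_n-h_n+f_n,
\]
where
\[
g_n\in T_j^{-1}\ZZ^m,\qquad h_n\in\ZZ,\qquad0\le e_{n,l}\le\epsilon_i/U_{i,l},\qquad0\le f_n\le\epsilon_i.
\]
By \eqref{eq:zero} we have $[x,\theta^0]+[u,\theta']=0$, and hence
\[
[u,\phi]=-[x,y]-[u,e]+[x,f]-[u,g]-[x,h].
\]
The last two terms lie in $T_j^{-1}\ZZ$, because $u_n\in\ZZ^m$ and $x_n\in T_j^{-1}\ZZ$. Since $j\le i+1$, the $l$-th coordinates of $u_a,u_b,u_c$ lie in $[0,U_{i,l}]$. So \eqref{eq:size} gives $\abs{[u,e]}\le3m\epsilon_i$ and $\abs{[x,f]}\le3\epsilon_i$. Also $\abs{[x,y]}\le\delta_c\le\epsilon_i$. Therefore
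\begin{equation}\label{eq:near}
\dist\big([u,\phi],\,T_j^{-1}\ZZ\big)\le(3m+4)\epsilon_i\le\frac1{10T_{i+2}}.
\end{equation}

Split each $\phi_n$ into its parts of level $j-1$, $j$, and $j+1$, taking a part to be zero if $n$ has no label of that level. By linearity of the bracket,
\[
[u,\phi]=\frac{D_{j-1}}{T_j}+\frac{D_j}{T_{j+1}}+\frac{D_{j+1}}{T_{j+2}}
\]
with integers $D_{j-1},D_j,D_{j+1}$. For $k\in\{j,j+1\}$, the entries of $u_a,u_b,u_c$ in the block with the parity of $k$ come from labels of level at most $k$, so they lie in $[0,q_k]$. Thus \eqref{eq:size} gives
\[
\abs{D_k}\le3\cdot528\cdot48\,q_k^4\le R_k/10\qquad\text{for }k\in\{j,j+1\}.
\]

Multiplying \eqref{eq:near} by $T_{j+1}\le T_{i+2}$ shows that $D_j+D_{j+1}/R_{j+1}$ is within $1/10$ of $R_j\ZZ$. So the integer $D_j$ is within $1/5$ of $R_j\ZZ$, and as $\abs{D_j}\le R_j/10$, it is zero. All three indices have a label of level $j$, and $D_j$ is the bracket of $\xi_j$ and $\zeta_j$ on these labels. By Proposition~\ref{prop:labels}, two of them coincide.

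Now suppose that $i=j$. Multiplying \eqref{eq:near} by $T_{j+2}$ and using $D_j=0$, we find that $D_{j+1}$ is within $1/10$ of $R_jR_{j+1}\ZZ$. Hence $D_{j+1}=0$. In this case all three indices have a label of level $j+1$, and Proposition~\ref{prop:labels} applies again.
\end{proof}

\subsection{The probability of a bad triple}

The following estimate applies to every triple, however far apart its indices are.

\begin{lemma}\label{lem:prob}
Let $a<b<c$ with $a\in I_i$ and $c\in I_j$. Conditional on any choice of the labels, the probability that this triple is bad is
\[
\lesssim T_j^{4\gamma}\,\delta_c\paren{1+\frac{T_{i+2}}{T_j}}.
\]
\end{lemma}

\begin{proof}
Let $b\in I_k$, so that $i\le k\le j$. We take a union bound over the possible first coordinates. Fix distinct numbers $x_a\in X_i$, $x_b\in X_k$, and $x_c\in X_j$. For $n\in\{a,b,c\}$, put
\[
v_n=(x_n,u_n),\qquad\theta_n=Sv_n+s,\qquad\bar y_n=\{\theta^0_n\},
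\]
and define $y_n$ from $\bar y_n$ and $w_n$ as before. We bound the probability that the three fixed values are admissible and $\abs{[x,y]}\le\delta_c$. Introduce the nonzero integers
\[
A=T_j(x_a-x_b),\qquad B=T_j(x_b-x_c),\qquad d=\gcd(A,B).
\]

The points $v_a,v_b,v_c$ are not collinear. By Lemma~\ref{lem:symmetric}(a), the class of $(\theta_a,\theta_b,\theta_c)$ modulo $\Gamma_i\times\Gamma_k\times\Gamma_j$ is uniform on the subgroup $G$ that is the image of the hyperplane $\{\theta:[v,\theta]=0\}$. We use two properties of $G$.

First, the coefficient of $\theta^0_c$ in $[v,\theta]$ is $x_a-x_b\ne0$. So forgetting this coordinate maps $G$ onto the whole torus of the remaining coordinates, which are therefore uniform and independent. These coordinates determine $\bar y_a$, $\bar y_b$, and admissibility. In particular, all three values are admissible with probability
\begin{equation}\label{eq:p1}
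(T_iT_kT_j)^{\gamma-1}.
\end{equation}

Second, choose integers $h,h'$ with $Bh+Ah'=-d$. The vector with $\theta^0_a=h$, $\theta^0_c=h'+d/A$, and all other coordinates zero lies on the hyperplane, since \eqref{eq:bracket} gives
\[
[v,\theta]=\frac{Bh+Ah'+d}{T_j}=0.
\]
Translation by its class in $G$ adds $d/A$ to $\bar y_c$ modulo $1$ and fixes the classes of all other coordinates. The orbits of this translation consist of $\abs A/d$ equally spaced points. Hence, conditional on the other coordinates, $\bar y_c$ lies in a given interval of length $L$ with probability at most $L+d/\abs A$.

If $\abs{[x,y]}\le\delta_c$, then $\abs{[x,\bar y]}\le\delta_c+3\epsilon_i\le4\epsilon_i$. Given $\bar y_a$ and $\bar y_b$, the latter inequality confines $\bar y_c$ to an interval of length $8\epsilon_iT_j/\abs A$. So, conditional on admissibility, it holds with probability at most
\begin{equation}\label{eq:p2}
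\frac{8\epsilon_iT_j+d}{\abs A}\le\frac{d\,(8\epsilon_iT_j+1)}{\abs A}.
\end{equation}

The events in \eqref{eq:p1} and \eqref{eq:p2} depend only on $S$ and $s$. Given $S$, $s$, $w_b$, and $w_c$, the bracket $[x,y]$ is an affine function of $w_a$ with slope $\epsilon_iB/T_j$. It therefore lies in $[-\delta_c,\delta_c]$ with conditional probability at most
\begin{equation}\label{eq:p3}
\frac{2\delta_cT_j}{\epsilon_i\abs B}.
\end{equation}

Multiply \eqref{eq:p1}, \eqref{eq:p2}, and \eqref{eq:p3}, and sum over distinct $x_a,x_b,x_c$. The probability that the triple is bad is at most
\[
2T_j^{3\gamma}\delta_c\paren{8+\frac1{\epsilon_iT_j}}
\sum_{x_a}\frac1{T_i}\sum_{x_b\ne x_a}\frac1{T_k\abs{x_a-x_b}}\sum_{x_c\ne x_b}\frac{\gcd(A,B)}{\abs B}.
\]
By \eqref{eq:gcd}, the innermost sum is at most $2\tau(\abs A)(1+\log T_j)$, where $\abs A\le T_j$. Since $x_a\in X_k$, the numbers $T_k(x_a-x_b)$ are distinct nonzero integers, and so
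\[
\sum_{x_b\ne x_a}\frac1{T_k\abs{x_a-x_b}}\le2(1+\log T_j).
\]
There are $T_i$ values of $x_a$. By the divisor bound, the triple sum is $O(T_j^\gamma)$. The lemma follows on substituting $1/\epsilon_i=10^5T_{i+2}$.
\end{proof}

\subsection{Deletion}

We \emph{discard} an index $c$ if it is not placed, if $x_c=x_a$ for some placed $a<c$, or if $c$ is the largest index of a bad triple.

\begin{proposition}\label{prop:discard}
Each index $c$ is discarded with probability $O(c^{-\gamma})$.
\end{proposition}

\begin{proof}
Let $c\in I_j$. Since $c\lesssim T_j$, it suffices to prove the bound $O(T_j^{-\gamma})$. Lemma~\ref{lem:placed} handles the first two reasons for discarding $c$. For the third, we sum the probability that $a<b<c$ is bad over all $a$ and $b$, distinguishing three cases.

Suppose that $a\in I_j$. By Lemma~\ref{lem:repeat}, the triple can be bad only if it has a repeated label at both levels $j$ and $j+1$. This has probability at most $9(q_jq_{j+1})^{-5}$. By Lemma~\ref{lem:prob}, the triple is bad with probability
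\[
\lesssim T_j^{4\gamma}\delta_c\,\frac{R_jR_{j+1}}{(q_jq_{j+1})^5}\lesssim\frac{T_j^{4\gamma}\delta_c}{q_j}.
\]

Suppose that $a\in I_{j-1}$. Now the triple needs a repeated label at level $j$, which has probability at most $3q_j^{-5}$. So it is bad with probability
\[
\lesssim T_j^{4\gamma}\delta_c\,\frac{R_j}{q_j^5}\lesssim\frac{T_j^{4\gamma}\delta_c}{q_j}.
\]
These two cases account for at most $c^2$ pairs $(a,b)$.

Finally, suppose that $a\in I_i$ with $i\le j-2$. Then $T_{i+2}\le T_j$, so the triple is bad with probability $O(T_j^{4\gamma}\delta_c)$. Since $a<N_{j-1}$ and $c\ge N_j$, the number of such pairs $(a,b)$ is at most
\[
cN_{j-1}\le c^2\,\frac{N_{j-1}}{N_j}=c^2R_{j+1}^{-1/(2-\eta)}\le\frac{c^2}{q_j}.
\]

Altogether, using \eqref{eq:stage}, the probability that $c$ is the largest index of a bad triple is
\[
\lesssim\frac{T_j^{4\gamma}c^2\delta_c}{q_j}\le T_j^{4\gamma-\kappa}c^\eta\lesssim T_j^{4\gamma-\kappa+0.51\eta}.
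\]
The last exponent equals $-4.2\cdot10^{-6}$, which is less than $-\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a dyadic block $\ZZ\cap[2^k,2^{k+1})$ contained in $I_1\cup\dots\cup I_J$. By Proposition~\ref{prop:discard} and Markov's inequality, more than half of its indices are discarded with probability $O(2^{-\gamma k})$. Choose a constant $k_0$, independent of $J$, such that $2^{k_0}\ge N_1$ and these bounds sum to less than $1$ over $k\ge k_0$. Then there is an outcome in which every such block with $k\ge k_0$ keeps at least half of its indices.

Fix this outcome, and list the surviving indices of these blocks as $n_1<\dots<n_L$. Note that $L\to\infty$ as $J\to\infty$. If $n_t\in[2^k,2^{k+1})$ with $k>k_0$, then the preceding block contains at least $2^{k-2}$ survivors, so $n_t\le8t$. In the first block, $n_t<2^{k_0+1}$. Hence $n_t\le Ct$ for all $t$, where $C=2^{k_0+3}$.

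Set $p_t^{(J)}=(x_{n_t},y_{n_t}/2)\in[0,1]^2$. Any three survivors $a<b<c$ have distinct first coordinates and do not form a bad triple. So they satisfy $\abs{[x,y]}>\delta_c$, and the corresponding triangle has area greater than $\delta_c/4$. It follows that
\[
\Delta\big(p_1^{(J)},\dots,p_n^{(J)}\big)\ge\tfrac14(Cn)^{-2+\eta}\qquad\text{for all }3\le n\le L.
\]

By compactness of the square and a diagonal argument, there is a sequence of values $J\to\infty$ along which $p_t^{(J)}$ converges for every $t$. Let $p_t$ be the limit. Area is continuous, so $\Delta(p_1,\dots,p_n)\ge\frac14(Cn)^{-2+\eta}$ for every $n\ge3$.
\end{proof}

\end{document}
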